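\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\br}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Reciprocal Sierpi\'nski carpets]{Uniformization of reciprocal Sierpi\'nski carpets by square carpets}
\author{Claude}
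\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Sierpi\'nski carpets can be mapped onto a square carpet of area zero by a homeomorphism that preserves the carpet modulus of the paths joining any two continua. The carpet may carry an arbitrary metric, and nothing is assumed about its measure or its peripheral disks. The map exists if and only if the carpet is reciprocal: the conjugate moduli of its quadrilaterals have product comparable to $1$, and its points have capacity zero. The map is unique once four corners are chosen, and a map that distorts these moduli by a bounded factor preserves them exactly.

We then show that a planar carpet of area zero is reciprocal if the diameters of its peripheral circles satisfy a square-summability bound at infinitely many scales around each point. This removes the quasiball assumption from the uniformization theorem of Ntalampekos, relaxes its fatness assumption, and turns its modulus inequalities into an equality. The result applies to the carpets of conformal loop ensembles.
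\end{abstract}

\maketitle

\section{Introduction}

A uniformizing map can often be assembled from the solutions of two extremal problems that are dual to each other. In a planar quadrilateral, the two families of paths joining opposite sides have moduli with product $1$, and the two extremal potentials are, after scaling, the coordinates of the conformal map onto a rectangle. Rajala \cite{Ra17} discovered that this relation governs the uniformization of metric surfaces. A metric plane of locally finite area is quasiconformally equivalent to a planar domain precisely when it is \emph{reciprocal}, meaning that the relation holds up to a constant and that points have capacity zero. In combinatorial settings the same extremal problems produce tilings by squares, as shown by Schramm \cite{Sc93} and by Cannon, Floyd, and Parry \cite{CFP94}.

The subject of this paper is the corresponding question for carpets. A \emph{Sierpi\'nski carpet} is a set $S=\Ch\setminus\bigcup_{i\ge0}Q_i$ with empty interior, where the \emph{peripheral disks} $Q_i$ are Jordan regions with disjoint closures and with diameters tending to $0$. It is a \emph{square carpet} if $Q_0$ is the exterior of a rectangle and the other disks are squares, all with sides parallel to the axes.

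Bonk \cite{Bo11} proved that carpets bounded by uniformly relatively separated uniform quasicircles are quasisymmetric to round carpets. Ntalampekos \cite[Theorem 3.1]{Nt20} dispensed with the separation. He considered planar carpets of area zero whose bounded peripheral disks are uniform quasiballs (each lies between two concentric balls of comparable radii) and are \emph{uniformly fat}, that is,
\[
\mathcal H^2(Q_i\cap B(z,r))\ge\tau r^2\qquad\text{for } z\in Q_i,\ r<\diam Q_i,
\]
with a fixed $\tau>0$. He mapped each such carpet onto a square carpet by a homeomorphism $f$ satisfying
\begin{equation}\label{eq:old}
\br{\md}\,\Gamma\le\md f(\Gamma),\qquad \br{\md}\,f(\Gamma)\le\md\Gamma
\end{equation}
for the family $\Gamma$ of paths joining two continua. Here $\md$ is the carpet modulus defined below, and $\br{\md}\le\md$ is a weaker variant.

Two later results weaken the geometric assumptions. By \cite{Nt23}, if $\sum\diam(\partial Q_i)^2<\infty$, then the carpet is the image of a round or square packing under a monotone ``packing-conformal'' map, which is injective when the disks are uniformly fat. Very recently, Aru, Bordereau, Rohde, and Werness \cite{ABRW26} added to this global summability a local one, condition \eqref{eq:LSS} below. Under the two conditions they showed that the Koebe maps of finitely connected approximations subconverge to a homeomorphism, and they verified both conditions for the conformal loop ensembles. Neither paper proves uniqueness or preservation of modulus; see the questions in \cite[Section 1]{Nt23} and \cite[Section 1.4]{ABRW26}.

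\subsection{Results}
We equip $S$ with \emph{any} metric $d$ that induces its topology. Thus every metric space homeomorphic to a carpet is allowed, and the sphere serves only as a topological model in which paths can cross the disks. We say that $S$ is \emph{planar} if $S\subset\C$ and $d$ is the Euclidean metric.

A path $\gamma$ in $\Ch$ is \emph{good} if $\mathcal H^1_d(\gamma\cap S)=0$. A \emph{weight} is a sequence $\lambda=(\lambda_i)_{i\ge0}$ of non-negative numbers, and we set
\[
\ell_\lambda(\gamma)=\sum_{i:\,Q_i\cap\gamma\ne\emptyset}\lambda_i .
\]
The weight is \emph{admissible} for a path family $\Gamma$ if $\ell_\lambda(\gamma)\ge1$ for all good $\gamma\in\Gamma$. The \emph{carpet modulus} $\md\Gamma$ is the infimum of $\|\lambda\|^2=\sum\lambda_i^2$ over admissible weights. This is the definition of \cite{Nt20}; it descends from \cite{Sc95} and \cite{BM13}. We write $\Gamma(E,F;X)$ for the family of paths in $X$ from $E$ to $F$, and omit $X$ if $X=\Ch$.

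A \emph{quadrilateral} of $S$ is a Jordan region $V\subset\Ch$ with $\partial V\subset S$ that contains the closure of every peripheral disk it meets, together with a division of $\partial V$ into four consecutive closed arcs $\Theta_1,\dots,\Theta_4$. Put
\[
M(V)=\md\Gamma(\Theta_1,\Theta_3;\br V),\qquad M^*(V)=\md\Gamma(\Theta_2,\Theta_4;\br V).
\]
For $p\in S$ let $Q(p)$ be the peripheral disk with $p$ on its boundary, or the empty set if there is none. The following definition is modeled on Rajala's.

\begin{definition}
The carpet $(S,d)$ is \emph{reciprocal} if the following hold.
\begin{enumerate}
\item[(Q)] There is $\kappa\ge1$ such that for every quadrilateral $V$ the moduli $M(V)$, $M^*(V)$ are positive and finite, and $\kappa^{-1}\le M(V)M^*(V)\le\kappa$.
\item[(P)] For every $p\in S$ and every neighborhood $U$ of $p$, we have $\md\Gamma(U',\Ch\setminus U;\Ch\setminus Q(p))\to0$ as the neighborhood $U'$ shrinks to $p$.
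\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
For a Sierpi\'nski carpet $S$ with an arbitrary metric the following are equivalent.
\begin{enumerate}
\item[(a)] $S$ is reciprocal.
\item[(b)] There is a homeomorphism $f$ from $S$ onto a square carpet $\RR$ of area zero such that
\[
\md\Gamma(E,F)=\md\Gamma(f(E),f(F))
\]
for all disjoint non-trivial continua $E,F\subset S$.
\item[(c)] There are $K\ge1$ and a homeomorphism $f$ from $S$ onto a square carpet $\RR$ of area zero such that, for all such $E,F$,
\[
K^{-1}\md\Gamma(f(E),f(F))\le\md\Gamma(E,F)\le K\md\Gamma(f(E),f(F)).
\]
\end{enumerate}
In this case \textup{(Q)} holds with $\kappa=1$, and every map as in \textup{(c)} satisfies \textup{(b)}. Moreover, for each division of $\partial Q_0$ into arcs $\Theta_1,\dots,\Theta_4$ there is exactly one such map that sends these arcs to the left, bottom, right, and top sides of an outer rectangle of the form $[0,1]\times[0,D]$.
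\end{theorem}

The second theorem gives a criterion that can be checked in the plane. Write $A(p,r)=\{z:r/2\le|z-p|\le r\}$.

\begin{theorem}\label{thm:LSS}
Let $S$ be a planar Sierpi\'nski carpet of area zero such that
\begin{equation}\label{eq:LSS}
\liminf_{r\to0}\frac1{r^2}\sum_i\diam(\partial Q_i\cap A(p,r))^2<\infty\qquad\text{for every }p\in S.
\end{equation}
Then $S$ is reciprocal.
\end{theorem}

No uniformity in $p$ is required, and neither is the global summability assumed in \cite{Nt23,ABRW26}. Uniformly fat disks satisfy \eqref{eq:LSS}; see \eqref{eq:fat}. The carpet of a conformal loop ensemble in the unit disk with parameter in $(8/3,4]$ almost surely has area zero \cite{SW12} and satisfies \eqref{eq:LSS} by \cite[Proposition 1.4]{ABRW26}. Hence:

\begin{corollary}\label{cor:main}
All conclusions of Theorem \ref{thm:main} hold for planar carpets of area zero with uniformly fat peripheral disks, and almost surely for the carpets of conformal loop ensembles with parameter in $(8/3,4]$.
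\end{corollary}

Since the equality in (b) implies \eqref{eq:old}, this contains \cite[Theorem 3.1]{Nt20}. Global summability is neither necessary nor sufficient for reciprocity (Section \ref{sec:ex}), but it gives more invariance. Call an injective path $\gamma$ a \emph{reduced arc} if each set $\gamma^{-1}(Q_i)$ is an interval or is empty.

\begin{prop}\label{prop:all}
If $S$ is reciprocal and $\sum\diam_d(\partial Q_i)^2<\infty$, then the map $f$ of Theorem \ref{thm:main}, extended homeomorphically to $\Ch$, satisfies $\md f(\Gamma)=\md\Gamma$ for every family $\Gamma$ of reduced arcs.
\end{prop}

Unlike \cite{Nt23,ABRW26}, we do not treat round targets, and Theorem \ref{thm:LSS} does not cover positive area. We also leave open whether (P) follows from (Q), as it does for metric surfaces \cite{NR24}.

\subsection{Organization of the paper}
In \cite{Ra17,Nt20} the second coordinate of the map is obtained by integrating along the level sets of the first. For a general metric we have no control on these level sets, so we solve the two extremal problems independently and prove that their solutions match.

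After the preliminaries in Sections \ref{sec:not} and \ref{sec:pre}, we introduce two kinds of functions. \emph{Potentials} (Section \ref{sec:pot}) come from admissible weights, and \emph{flux functions} (Section \ref{sec:flux}) come from measures on paths. The central step, in Section \ref{sec:area}, is an area inequality for two functions of the same kind. For potentials it improves the lower bound in (Q) to $1$, and for flux functions it improves the upper bound to $1$. Section \ref{sec:LSS} contains the proof of Theorem \ref{thm:LSS}. The implication (a)$\Rightarrow$(b) occupies Sections \ref{sec:def}--\ref{sec:reg}, and the rest of Theorem \ref{thm:main} is proved in Section \ref{sec:nec}.

\section{Notation and terminology}\label{sec:not}

Paths are defined on compact intervals, and we use the same letter for a path and its image. ``Disk'' means peripheral disk. We write $S^\circ=S\setminus\bigcup\partial Q_i$ and $\osc_Aw=\sup_Aw-\inf_Aw$, and $|A|$ denotes Lebesgue measure.

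A \emph{block} is a set $X$ obtained by removing from $\Ch$ finitely many (possibly no) Jordan regions with disjoint closures, such that $\partial X\subset S$ and every disk that meets $X$ has closure in $\inter X$. Examples are $\Ch\setminus Q(p)$ and the closure of a quadrilateral. The set $S\cap X$ is a carpet, hence a locally connected continuum. A continuous real function $w$ given only on $S\cap X$ will be extended continuously to $X$ so that $w(\br Q_i)=w(\partial Q_i)$, by Tietze's theorem.

We use the following facts of plane topology.
\begin{enumerate}
\item[(T1)] Every homeomorphism between carpets extends to a homeomorphism of the sphere \cite{Wh58}. By Moore's theorem \cite{Mo25}, the map $\pi$ that collapses each $\br Q_i$ to a point maps $\Ch$ onto a sphere, and the closure of a quadrilateral onto a closed Jordan region. We call the points $\pi(Q_i)$ \emph{marked}. They are countable, so arcs can be perturbed to avoid them. A Jordan region whose boundary has no marked points lifts to a quadrilateral. The same holds if only the disks inside a given quadrilateral are collapsed and the Jordan region lies in its image.
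\item[(T2)] In a closed Jordan region with four sides, a continuum joining $\Theta_1$ to $\Theta_3$ meets every continuum joining $\Theta_2$ to $\Theta_4$. If $w$ is continuous, $w<t$ on $\Theta_1$, and $w>t$ on $\Theta_3$, then $\{w=t\}$ contains a continuum joining $\Theta_2$ to $\Theta_4$.
\item[(T3)] If a continuous function on a continuum takes values $s<t$, then it maps some subcontinuum onto $[s,t]$. The same holds for paths and subpaths.
\end{enumerate}

Finally, let $P_i$ be disjoint open planar sets that are fat with constant $\tau$. If $\delta=\diam(\br P_i\cap\br B(p,r))>0$, then $B(p,3r)$ contains a ball of radius $\delta/2$ centered in $P_i$. Comparing areas, we get
\begin{equation}\label{eq:fat}
\sum_i\diam(\br P_i\cap\br B(p,r))^2\le C(\tau)r^2 .
\end{equation}
This applies in particular to disjoint open squares.

\section{Preliminaries}\label{sec:pre}

\subsection{Exceptional families}
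We have $\md\Gamma=0$ if and only if there is a weight $\sigma\in\ell^2$ with $\ell_\sigma(\gamma)=\infty$ for all good $\gamma\in\Gamma$; to find $\sigma$, add admissible weights with summable norms. Accordingly, a property holds for \emph{a.e.\ good path} if for some $\sigma\in\ell^2$ it holds for all good paths with $\ell_\sigma(\gamma)<\infty$. This class of paths is closed under taking subpaths and under concatenation.

If $\lambda^n\to\lambda$ in $\ell^2$, then along a subsequence $\ell_{|\lambda^n-\lambda|}(\gamma)\to0$ for a.e.\ good path. This is Fuglede's lemma, and it follows by choosing the subsequence so that $\sigma=\sum n|\lambda^n-\lambda|\in\ell^2$. Call $\lambda\in\ell^2$ \emph{weakly admissible} for $\Gamma$ if $\ell_\lambda(\gamma)\ge1$ for a.e.\ good $\gamma\in\Gamma$. These weights form a closed convex set. Hence, if $\md\Gamma<\infty$, there is a weakly admissible weight with $\|\lambda\|^2=\md\Gamma$, which we call \emph{extremal}.

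We also use Mazur's lemma. In particular, a bounded sequence in $\ell^2$ that tends to $0$ coordinatewise has convex combinations of arbitrarily small norm.

\subsection{Sobolev functions}

\begin{lemma}\label{lem:density}
Let $B_i\subset\R^n$ be non-empty compact sets with $\diam B_i\le a_i$, where $\sum a_i^n<\infty$. Then for a.e.\ $z\notin\bigcup B_i$ we have
\begin{equation}\label{eq:density}
\sum_{i:\,\dist(z,B_i)\le r}a_i^n=o(r^n)\qquad\text{as }r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, a.e.\ $z$ satisfies $\dist(z,B_i)>a_i$ for all but finitely many $i$. If also $z\notin\bigcup B_i$ and $r$ is small, then every $B_i$ in the sum lies in $B(z,2r)$. Choose $z_i\in B_i$ and let $\mu=\sum a_i^n\delta_{z_i}$. This finite measure is singular, so $\mu(B(z,2r))=o(r^n)$ for a.e.\ $z$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $w$ be continuous on a block $X$, let $\lambda_i\ge\osc_{Q_i}w$ for $Q_i\subset X$, and let $\gamma\subset X$ be a path with $\ell_\lambda(\gamma)<\infty$. Then either
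\begin{equation}\label{eq:cover}
\Bigl|w(\gamma)\setminus\bigcup_{i:\,Q_i\cap\gamma\ne\emptyset}w(\br Q_i)\Bigr|=0,
\end{equation}
or for each $\varepsilon>0$ there is a subpath $\gamma'$ with $\ell_\lambda(\gamma')<\varepsilon\osc_{\gamma'}w$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:density} with $n=1$ to the intervals in \eqref{eq:cover}, with $a_i=\lambda_i$. If \eqref{eq:cover} fails, some interior point $t$ of $w(\gamma)$ satisfies \eqref{eq:density}. A subpath with $w(\gamma')=[t-r,t+r]$ then has $\ell_\lambda(\gamma')=o(r)$.
\end{proof}

A continuous function $w$ on a block $X$ is a \emph{Sobolev function} if there is a weight $\lambda\in\ell^2$ such that
\begin{equation}\label{eq:ug}
\osc_\gamma w\le\ell_\lambda(\gamma)
\end{equation}
for a.e.\ good path $\gamma\subset\inter X$; compare \cite[Chapter 2]{Nt20}. Paths inside a single disk show that $\lambda_i\ge\osc_{Q_i}w$. By Lemma \ref{lem:cover}, \eqref{eq:cover} holds for a.e.\ good path in $\inter X$. Hence one can always take $\lambda_i=\osc_{Q_i}w$ in \eqref{eq:ug}.

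\subsection{Reduced arcs}

\begin{lemma}\label{lem:reduce}
For each path $\gamma$ with distinct endpoints there is a reduced arc $\gamma'$ with the same endpoints, such that $\gamma'\cap S\subset\gamma\cap S$ and $\gamma'$ meets only disks that $\gamma$ meets.
\end{lemma}

\begin{proof}
Write $p\sim q$ if $p=q$, or if $p,q\in\br Q_i$ for a disk $Q_i$ met by $\gamma\colon[0,1]\to\Ch$. This is a closed equivalence relation. Consider the closed sets $T\subset[0,1]$ containing $0$ and $1$ such that $\gamma(s)\sim\gamma(t)$ for each complementary interval, or \emph{gap}, $(s,t)$ of $T$. Since the relation is closed, the intersection of a chain of such sets is again one. By Zorn's lemma there is a minimal $T$. Minimality means that if $s<t$ lie in $T$ and $\gamma(s)\sim\gamma(t)$, then $(s,t)$ is a gap.

Let $\gamma'=\gamma$ on $T$. On a gap $(s,t)$ let $\gamma'$ be constant if $\gamma(s)=\gamma(t)$, and otherwise let it be an arc through the corresponding $Q_i$. Each disk is used for at most one gap, so $\gamma'$ is continuous. After the intervals of constancy are removed, it is a reduced arc.
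\end{proof}

\begin{lemma}\label{lem:transfer}
Let $d,d'$ be two metrics on $S$. Suppose there is $\lambda\in\ell^2$ such that $d'(p,q)\le\ell_\lambda(\gamma)$ for a.e.\ $d$-good path $\gamma$ with endpoints $p,q\in S$. Then $\md_d\Gamma\le\md_{d'}\Gamma$ if $\Gamma$ consists of reduced arcs, and also if $\Gamma=\Gamma(E,F;X)$ for a block $X$ and disjoint sets $E,F$. Moreover, every $d'$-Sobolev function is $d$-Sobolev.
\end{lemma}

\begin{proof}
Let $\gamma$ be a $d$-good reduced arc with $\ell_\lambda(\gamma)<\infty$, all of whose subarcs satisfy the assumed inequality. Removing $Q_0,\dots,Q_n$ from $\gamma$ leaves finitely many subarcs $\gamma_j$, and no disk meets two of them. Thus
\[
\sum_j\diam_{d'}(\gamma_j\cap S)\le\sum_{i>n,\ Q_i\cap\gamma\ne\emptyset}\lambda_i\to0\qquad\text{as }n\to\infty.
\]
So a.e.\ $d$-good reduced arc is $d'$-good, which gives the first assertion. The others follow from Lemma \ref{lem:reduce}, applied in the last case to the subpath between any two points of a path.
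\end{proof}

\subsection{Measures on paths}
We give the space of paths $[0,1]\to\Ch$ the uniform topology. The functions $\ell_\lambda$ are lower semicontinuous. The good paths form a Borel set, since $\mathcal H^1_\infty(\gamma\cap S)<\varepsilon$ is an open condition. The reduced arcs also form a Borel set. The \emph{barycenter} of a finite Borel measure $\nu$ on paths is the weight $b_i=\nu\{\gamma:\gamma\cap Q_i\ne\emptyset\}$. Note that
\begin{equation}\label{eq:bary}
\int\ell_\lambda\,d\nu=\sum_i\lambda_ib_i .
\end{equation}
So if $\nu$ is carried by good paths and $b\in\ell^2$, then a property of a.e.\ good path holds $\nu$-a.e.

The next lemma is the carpet version of a theorem of Ambrosio, Di Marino, and Savar\'e \cite{ADS15}, and we follow their use of capacitability.

\begin{lemma}\label{lem:dual}
If $\Gamma$ is a Borel family of good paths and $\md\Gamma>m>0$, then $\Gamma$ carries a probability measure whose barycenter satisfies $\|b\|^2\le1/m$.
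\end{lemma}

\begin{proof}
For an arbitrary set $A$ of paths let $c(A)$ be the minimum of $m+1$ and $\inf\{\|\lambda\|^2:\ell_\lambda\ge1\text{ on }A\}$. We check that $c$ is a Choquet capacity. It is monotone, and it is outer regular because the sets $\{\ell_\lambda>1\}$ are open. Let $A_n$ increase, with $\ell_{\lambda^n}\ge1$ on $A_n$ and $\|\lambda^n\|\le C$. Replacing the $\lambda^n$ by convex combinations of later terms, we may assume that $\sum\|\lambda^n-\lambda\|<\varepsilon$ for some $\lambda$. The weight $\lambda+\sum|\lambda^n-\lambda|$ has norm at most $C+\varepsilon$ and gives length at least $1$ on $\bigcup A_n$. So $c$ is continuous along increasing unions.

By Choquet's theorem \cite[Theorem 30.13]{Ke95}, there is a compact $A\subset\Gamma$ with $c(A)>m$. Fix $n$, and consider the vectors $\xi\in\R^{n+1}$ that dominate $(b_0,\dots,b_n)$ for some probability measure on $A$. They form a convex set. It is closed, because these measures form a weakly compact set on which each $b_i$ is lower semicontinuous. Let $\xi$ be its element of least norm. If $\xi\ne0$, comparison with Dirac measures gives $\ell_\xi\ge\|\xi\|^2$ on $A$, so $\|\xi\|^{-2}\ge c(A)>m$. Hence some probability measure $\nu_n$ on $A$ has $\sum_{i\le n}b_i^2\le1/m$. Any weak limit point of the $\nu_n$ is as required.
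\end{proof}

\section{Potentials}\label{sec:pot}

In this section $X$ is either $\Ch$ or the closure of a quadrilateral, and $E,F\subset S\cap X$ are disjoint non-trivial continua. Call $p\in S\cap X$ \emph{regular} if for each weight $\sigma\in\ell^2$ and each $\varepsilon>0$ there is a neighborhood $U$ of $p$ with the following property: any two disjoint continua $C\supset E$, $C'\supset F$ in $S\cap X$ that meet $U$ are joined by a good path $\gamma\subset X$ with $\ell_\sigma(\gamma)<\varepsilon$.

For a path $\gamma$, let $\widehat\gamma$ be the union of $\gamma\cap S$ and the boundaries of the disks that $\gamma$ meets. This is a continuum in $S$.

\begin{lemma}\label{lem:potential}
Let $\lambda$ be weakly admissible for $\Gamma(E,F;X)$. There is a function $w\colon S\cap X\to[0,1]$, equal to $0$ on $E$ and to $1$ on $F$, that is continuous at every regular point and satisfies $\osc_{\widehat\gamma}w\le\ell_\lambda(\gamma)$ for a.e.\ good path $\gamma\subset X$.
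\end{lemma}

We call $w$ the \emph{potential} of $\lambda$. If all points are regular, then its extension to $X$ satisfies \eqref{eq:ug} for a.e.\ good path in $X$, and is in particular a Sobolev function.

\begin{proof}
Choose $\sigma\in\ell^2$ so that $\lambda$ is admissible for the paths of $\Gamma(E,F;X)$ in the class $\mathcal G$ of good paths $\gamma\subset X$ with $\ell_\sigma(\gamma)<\infty$. For $p\in S\cap X$ let $\varphi(p)$ be the minimum of $1$ and the infimum of $\ell_\lambda$ over the paths in $\mathcal G$ from $E$ to $p$. Then $\varphi=0$ on $E$ and $\varphi=1$ on $F$. If $\gamma\in\mathcal G$, any two points of $\widehat\gamma$ are joined by a good path meeting only disks that $\gamma$ meets. Hence $\osc_{\widehat\gamma}\varphi\le\ell_\lambda(\gamma)$.

Define
\[
w(p)=\sup\{\textstyle\inf_L\varphi:\ L\subset S\cap X\text{ is a continuum joining $p$ to $F$}\}.
\]
Then $0\le w\le\varphi$, and $w=1$ on $F$. If $p,q$ lie in a continuum $L\subset S\cap X$, then $w(q)\ge\min\{w(p),\inf_L\varphi\}$ and $w(p)\le\sup_L\varphi$. Thus $\osc_Lw\le\osc_L\varphi$, and the asserted inequality follows.

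Suppose that $w$ is discontinuous at a regular point $p$. Then there are $s<t$ and points $q,q'$ arbitrarily near $p$ with $w(q)<s$ and $w(q')>t$. Take $U$ for the weight $\lambda+\sigma$ and $\varepsilon=t-s$. By local connectedness, we may assume that $q,q'$ lie in a continuum $L\subset U\cap S\cap X$. There is a continuum $C'\supset F\cup\{q'\}$ on which $\varphi>t$. Since $w(q)<s$, some point of $L$ has $\varphi<s$, and so it is joined to $E$ by a path $\gamma\in\mathcal G$ with $\ell_\lambda(\gamma)<s$. Then $\varphi<s$ on $C=E\cup\widehat\gamma$. By regularity, $C$ and $C'$ are joined by a path in $\mathcal G$ of $\lambda$-length less than $t-s$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $S$ be reciprocal, let $U_0$ be a neighborhood of $p\in S\cap X$, and let $m>0$. There is a neighborhood $U$ of $p$ such that $\md\Gamma(C,C';X)\ge m$ for all disjoint continua $C,C'\subset S\cap X$ that meet both $U$ and $\Ch\setminus U_0$. In particular, all points are regular.
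\end{lemma}

\begin{proof}
The last claim follows by taking $m>\|\sigma\|^2/\varepsilon^2$ and a set $U_0$ that contains neither $E$ nor $F$.

\textbf{Case 1:} $p\in\partial X$ or $p\notin S^\circ$. Let $V_0=\inter X$ if $p\in\partial X$, and $V_0=\Ch\setminus\br{Q(p)}$ otherwise. Collapse the disks in $V_0$, and identify the result with a half-plane so that $p=0$. Consider a small half-annulus centered at $0$ whose boundary has no marked points. It lifts to a quadrilateral $V$ with $\br V\subset X\cap U_0$; let $\Theta_1,\Theta_3$ be its round sides. By (P), $M(V)\to0$ as the inner radius tends to $0$. So by (Q) we can arrange that $M^*(V)\ge m$. If $U$ is small, then $C$ and $C'$ contain continua joining the round sides in $\br V$. Thus every path in $\Gamma(\Theta_2,\Theta_4;\br V)$ has a subpath joining $C$ and $C'$.

\textbf{Case 2:} $p\in S^\circ\cap\inter X$. By (P) there are more than $9m$ small disjoint closed annuli centered at $\pi(p)$, with no marked points on their boundaries, such that the paths crossing the lift of any one of them have modulus less than $1/(9\kappa m)$. Let $\pi(U)$ be surrounded by all of them. Suppose that $\lambda$ is admissible for $\Gamma(C,C';X)$ and $\|\lambda\|^2<m$. Then in one of the annuli, say $A$, all marked points have $\lambda_i<1/3$.

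Take continua $L\subset\pi(C)\cap A$ and $L'\subset\pi(C')\cap A$ that cross $A$. They are disjoint, since otherwise a crosscut of a single disk with $\lambda_i<1/3$ would join $C$ and $C'$. Neither of them separates the two components of the complement of $A$, because the other one joins these components. By Janiszewski's theorem, $L\cup L'$ does not separate them either. So we can remove from $A$ a thin crossing strip that misses $L\cup L'$ and has no marked points on its boundary.

What remains lifts to a quadrilateral $V$ with $M(V)<1/(9\kappa m)$, and hence $M^*(V)>9m>\|3\lambda\|^2$. So some good path in $\Gamma(\Theta_2,\Theta_4;\br V)$ has $\lambda$-length less than $1/3$. Its projection meets $L$ and $L'$. Adding arcs in at most two disks of $V$, we obtain a good path from $C$ to $C'$ of $\lambda$-length less than $1$. This is a contradiction.
\end{proof}

\section{Flux functions}\label{sec:flux}

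A continuous function $w$ on a block $X$ is a \emph{flux function} if there is a finite measure $\nu$ on good paths, with barycenter $b\in\ell^2$, such that
\begin{equation}\label{eq:flux}
\osc_Lw\le\nu\{\gamma:\gamma\cap L\ne\emptyset\}\qquad\text{for every continuum }L\subset X.
\end{equation}
Then $\osc_{Q_i}w\le b_i$. To construct such functions we need measures that are \emph{diffuse}, meaning that $\nu\{\gamma:p\in\gamma\}=0$ for all $p\in\Ch$.

\begin{lemma}\label{lem:diffuse}
Assume \textup{(P)}. Let $\Gamma$ be a Borel family of good reduced arcs in a block $X$, with endpoints on $\partial X$, and let $\md\Gamma>m>0$. There is a diffuse probability measure with $\|b\|^2\le1/m$, carried by reduced arcs that are obtained from members of $\Gamma$ by changing them within the disks they meet.
\end{lemma}

\begin{proof}
Take $\nu$ from Lemma \ref{lem:dual}. If $p\in S$ lies on $\gamma\in\Gamma$, then $\gamma$ has a non-constant subarc that starts at $p$ and avoids $Q(p)$. Indeed, if $\gamma$ meets $Q(p)$, it does so along a single interval, and its endpoints lie outside $\br{Q(p)}$. By (P), the arcs of $\Gamma$ through $p$ have modulus zero, so they are $\nu$-null.

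To treat points in the disks, identify each $\br Q_i$ homeomorphically with the closed unit ball of $\C$, and choose a point $\zeta$ uniformly in that ball, independently of $\gamma$. In each disk that $\gamma$ meets, replace $\gamma$ by the two segments that join $\zeta$ to the points of entry and exit. This Borel operation changes neither $\gamma\cap S$ nor the barycenter. For fixed $\gamma$ and $p\in Q_i$, the new arc contains $p$ only if $\zeta$ lies on one of two lines. So its law is diffuse.
\end{proof}

Now let $W$ be any closed Jordan region with sides $\Theta_1,\dots,\Theta_4$, and let $\nu$ be a diffuse probability measure on $\Gamma(\Theta_1,\Theta_3;W)$. Define
\begin{equation}\label{eq:stream}
\theta(p)=\nu\{\gamma:\text{every path in $W$ from $\Theta_2$ to $p$ meets $\gamma$}\},\qquad p\in W.
\end{equation}
The condition on $\gamma$ is closed. We have $\theta=0$ on $\Theta_2$ and $\theta=1$ on $\Theta_4$. A continuum $L\subset W$ that misses $\gamma$ lies in one path component of $W\setminus\gamma$, so $\theta$ satisfies the inequality in \eqref{eq:flux}. Since $\nu$ is diffuse, $\theta$ is continuous. Together with Lemmas \ref{lem:reduce} and \ref{lem:diffuse}, this proves:

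\begin{corollary}\label{cor:flux}
Assume \textup{(P)}. If $V$ is a quadrilateral and $0<m<M(V)$, there is a flux function $\theta\colon\br V\to[0,1]$, equal to $0$ on $\Theta_2$ and to $1$ on $\Theta_4$, with $\sum_{Q_i\subset V}(\osc_{Q_i}\theta)^2\le1/m$.
\end{corollary}

\section{The area inequality}\label{sec:area}

Let $X$ be a block, $E_0,E_1\subset X$ disjoint continua, and $u\colon X\to[0,1]$ a continuous function with $u=0$ on $E_0$ and $u=1$ on $E_1$. We call $u$ \emph{straight} if, for all $t$, each point of $\{u<t\}$ is joined to $E_0$ by a path in that set, and each point of $\{u>t\}$ is joined to $E_1$ by a path in that set. The next lemma is a form of Lebesgue's straightening procedure.

\begin{lemma}\label{lem:straight}
There is a straight function $\tilde u$, with the same values on $E_0\cup E_1$, such that $\osc_L\tilde u\le\osc_Lu$ for all continua $L\subset X$. In particular, if $u$ is a Sobolev function or a flux function, then so is $\tilde u$.
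\end{lemma}

\begin{proof}
Let $u_1(p)$ be the infimum of $\max_\beta u$ over paths $\beta\subset X$ from $E_0$ to $p$. Let $\tilde u(p)$ be the supremum of $\min_\beta u_1$ over paths from $E_1$ to $p$. Two points $p,q$ of a continuum $L$ can be joined by paths arbitrarily near $L$, so $u_1(q)\le\max\{u_1(p),\max_Lu\}$. Since $u_1\ge u$, this gives $\osc_Lu_1\le\osc_Lu$. In the same way $\tilde u\le u_1$ and $\osc_L\tilde u\le\osc_Lu_1$. Hence both functions are continuous. The values on $E_0\cup E_1$ and the condition on $\{\tilde u>t\}$ are clear.

Let $\tilde u(p)<t\le1$, and let $O$ be the component of $\{\tilde u<t\}$ containing $p$. If $u_1<t$ at some point of $O$, then that point is joined to $E_0$ in $\{u_1<t\}\subset\{\tilde u<t\}$, as required. Otherwise, take any path from $E_1$ to $p$, and let $q$ be its last point outside $O$. Then $\tilde u(q)\ge t$, and $u_1\ge t$ on the rest of the path. This gives $\tilde u(p)\ge t$, a contradiction.
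\end{proof}

Let $v$ be another continuous function on $X$. We call $(u,v)$ a \emph{frame} over an interval $J$ if, for all but finitely many $t\in J$, the set $\{v=t\}$ is disjoint from $\partial X\setminus(E_0\cup E_1)$ and contains a continuum joining $E_0$ to $E_1$. The basic example, by (T2), is a pair of functions from $\br V$ to $[0,1]$ with
\begin{equation}\label{eq:sides}
u|_{\Theta_1}=v|_{\Theta_2}=0,\qquad u|_{\Theta_3}=v|_{\Theta_4}=1 .
\end{equation}
We will use the following consequence of (Q):
\begin{enumerate}
\item[(L)] There is $c_0>0$ with $\max\{\md\Gamma(\Theta_1,\Theta_3),\md\Gamma(\Theta_2,\Theta_4)\}\ge c_0$ for all quadrilaterals.
\end{enumerate}

\begin{prop}\label{prop:area}
Let $(u,v)$ be a frame over $J$ on a block $X$. Suppose that either
\begin{enumerate}
\item[(i)] $S$ satisfies \textup{(L)} and $u,v$ are Sobolev functions, or
\item[(ii)] $S$ is reciprocal and $u,v$ are flux functions.
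\end{enumerate}
Then
\begin{equation}\label{eq:area}
|J|\le\sum_{Q_i\subset X}\osc_{Q_i}u\cdot\osc_{Q_i}v .
\end{equation}
If $u$ is straight, then the rectangles $B_i=u(\br Q_i)\times v(\br Q_i)$ cover almost all of $[0,1]\times J$.
\end{prop}

Here is the idea. Near a typical uncovered point the rectangles $B_i$ are negligible. We build a quadrilateral whose crossings, in both directions, must travel a definite distance through the preimage of a small neighborhood of that point. Its two moduli are then both small in case (i) and both large in case (ii).

\begin{proof}
By Lemma \ref{lem:straight} it suffices to prove the last claim. Suppose it fails. Put $\Phi=(u,v)$ and use the maximum norm in $\R^2$. In case (i) let $a_i=\diam B_i$. In case (ii) let $\nu$ be the sum of the measures for $u$ and $v$, and let $a$ be its barycenter. In both cases $a\in\ell^2$ and $a_i\ge\diam B_i$.

Choose a point $z=(z_1,z_2)\in(0,1)\times J$ outside $\bigcup B_i$ that satisfies \eqref{eq:density}, such that $z_2$ is not one of the finitely many excluded levels. Let $T$ be a continuum joining $E_0$ to $E_1$ in a level set of $v$ other than $\{v=z_2\}$. Then $z\notin\Phi(N)$, where $N=\partial X\cup E_0\cup E_1\cup T$. Fix $0<\eta<1/16$, and put
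\[
G=\{p\in X:|\Phi(p)-z|<5r\},\qquad I=\{i:Q_i\cap G\ne\emptyset\}.
\]
We take $r$ so small that $2r<z_1<1-2r$, $\br G\cap N=\emptyset$, and
\begin{equation}\label{eq:small}
\sum_{i\in I}a_i^2\le\eta r^2 .
\end{equation}

\textbf{Step 1:} Four continua. By (T3) there is a continuum $A_2\subset\{v=z_2\}$ with $u(A_2)=[z_1-2r,z_1+2r]$. Since $u$ is straight, there is a path $A_3$ from $A_2$ to $E_1$ in $\{u>z_1+r\}$, and a path $\beta$ from $E_0$ to $A_2$ in $\{u<z_1-r\}$.

Given a continuum $A_j$ with $\Phi(A_j)\subset B(z,3r)$, define
\[
h_j(p)=\min\bigl\{r,\ \inf\{\diam\Phi(L):L\subset X\text{ is a continuum joining $A_j$ to $p$}\}\bigr\}
\]
on $X$, and $h_j=r$ outside $X$. Then $h_j=r$ outside $G$, and $\osc_Lh_j\le\diam\Phi(L)$ for continua $L\subset X$. So $h_j$ is continuous on $\Ch$. By \eqref{eq:small}, it oscillates by less than $r/4$ on each $\br Q_i$.

Let $q$ be the first point of $\beta$ at which $h_2=3r/4$. There is a continuum $A_1$ joining $q$ to $A_2$ with $\diam\Phi(A_1)<r$. We have $\Phi(A_1)\subset B(z,3r)$ and $u<z_1$ on $A_1$, so $h_1=r$ on $A_3$. Let $A_4$ be the union of $E_1$, $T$, $E_0$, and the part of $\beta$ up to $q$. Then $A_1,\dots,A_4$ are continua, cyclically consecutive ones intersect, and
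\[
h_j=0\ \text{ on }A_j,\qquad h_j\ge3r/4\ \text{ on }A_{j+2},\qquad j=1,2.
\]

\textbf{Step 2:} A quadrilateral. By the bound on the oscillations of $h_j$, the continua $\pi(A_k)$ have connected open neighborhoods $O_k$ such that $h_j<r/4$ on $\pi^{-1}(O_j)$ and $h_j>r/2$ on $\pi^{-1}(O_{j+2})$. Choose arcs in $O_1,\dots,O_4$ without marked points, such that cyclically consecutive arcs intersect. Opposite arcs are disjoint. Shorten the second and fourth arcs to minimal arcs joining the first to the third, and then shorten the first and third arcs accordingly. This gives a Jordan curve. Its lift bounds a quadrilateral $V$ with
\[
h_j<r/4\ \text{ on }\Theta_j,\qquad h_j>r/2\ \text{ on }\Theta_{j+2},\qquad j=1,2.
\]
By (T3), every continuum (or path) joining $\Theta_j$ to $\Theta_{j+2}$ contains a continuum (or subpath) $L$ with $h_j(L)=[r/4,r/2]$. It satisfies
\begin{equation}\label{eq:L}
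L\subset G\setminus(\Theta_j\cup\Theta_{j+2}),\qquad\diam\Phi(L)\ge r/4 .
\end{equation}

\textbf{Step 3:} The contradiction. In case (i), \eqref{eq:L} and \eqref{eq:ug} show that the weight equal to $4a_i/r$ for $i\in I$, and to $0$ otherwise, is weakly admissible for both families $\Gamma(\Theta_j,\Theta_{j+2})$. Both moduli are therefore at most $16\eta$. For small $\eta$ this contradicts (L).

In case (ii), let $\lambda$ be extremal for $M(V)$, and let $w$ be its potential, which is continuous on $\br V$ by Lemma \ref{lem:regular}. For each $t\in(0,1)$, by (T2) and \eqref{eq:L}, the set $\{w=t\}$ contains a continuum $L\subset V\cap G$ with $\diam\Phi(L)\ge r/4$. So by \eqref{eq:flux},
\[
\nu\{\gamma:t\in w(\gamma\cap V\cap G)\}\ge r/4 .
\]
The set $\gamma\cap V\cap G$ is a countable union of subpaths of $\gamma$, and for $\nu$-a.e.\ $\gamma$ each of them satisfies \eqref{eq:cover}. By Fubini's theorem, \eqref{eq:bary}, and \eqref{eq:small},
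\[
\frac r4\le\int|w(\gamma\cap V\cap G)|\,d\nu(\gamma)\le\sum_{i\in I}\lambda_ia_i\le M(V)^{1/2}\eta^{1/2}r .
\]
Thus $M(V)\ge1/(16\eta)$, and in the same way $M^*(V)\ge1/(16\eta)$. For small $\eta$ this contradicts (Q).
\end{proof}

\begin{corollary}\label{cor:one}
If $S$ is reciprocal, then $M(V)M^*(V)=1$ for every quadrilateral $V$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:area} and the Cauchy--Schwarz inequality to two pairs satisfying \eqref{eq:sides}. The potentials of the two extremal weights give $1\le M(V)M^*(V)$. The flux functions of Corollary \ref{cor:flux} give $1\le1/(mm^*)$ whenever $0<m<M(V)$ and $0<m^*<M^*(V)$.
\end{proof}

\section{Reciprocity of planar carpets}\label{sec:LSS}

\begin{proof}[Proof of Theorem \ref{thm:LSS}]
For $p\in S$ and $r>0$ put $\delta_i=\diam(\partial Q_i\cap A(p,r))$. Call $r$ a \emph{$\Lambda$-radius} at $p$ if $\sum\delta_i^2\le\Lambda r^2$. By assumption, each $p$ has arbitrarily small $\Lambda$-radii for some $\Lambda=\Lambda(p)\in\mathbb N$. Let $C_t=\partial B(p,t)$. Since $S$ has area zero, $C_t$ is good for a.e.\ $t$. A small circle $C_t$ meets $S$, so it meets $\partial Q_i$ whenever it meets $Q_i$. Hence, for small $r$ and every weight $\sigma$,
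\begin{equation}\label{eq:circles}
|\{t\in[r/2,r]:C_t\cap Q_i\ne\emptyset\}|\le\delta_i,\qquad\int_{r/2}^r\ell_\sigma(C_t)\,dt\le\sum_i\sigma_i\delta_i .
\end{equation}

\textbf{Step 1:} Condition (P). If $\gamma$ is good, then $|\cdot-p|$ maps $\gamma\cap S$ to a null set. So the weight $(2\delta_i/r)$ is admissible for the paths crossing $A(p,r)$. Covering a side of a quadrilateral by finitely many small balls $B(p,r/2)$, where $r$ is a $\Lambda(p)$-radius, we see that $M(V)$ and $M^*(V)$ are finite. Now omit the coordinate corresponding to $Q(p)$. As $r\to0$ through $\Lambda$-radii, these weights are bounded in $\ell^2$ and tend to $0$ coordinatewise. Mazur's lemma gives (P).

\textbf{Step 2:} All points are regular. Let $\sigma\in\ell^2$ and $\varepsilon>0$. The weights of Step 1 tend weakly to $0$. So by \eqref{eq:circles} there are arbitrarily small good circles $C_t$ whose $\sigma$-length, not counting $Q(p)$, is less than $\varepsilon$. If $p\in S^\circ\cap\inter X$, such a circle meets every continuum that contains $E$ or $F$ and comes close enough to $p$. Otherwise let $V_0$ be as in Case 1 of Lemma \ref{lem:regular}. The circle contains a crosscut of the Jordan region $V_0$ that cuts off a small relative neighborhood of $p$ in $\br V_0$. This crosscut lies in $X\setminus Q(p)$, and it meets all such continua.

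\textbf{Step 3:} The area inequality. Let $u,v\colon\br V\to[0,1]$ satisfy \eqref{eq:sides}, and suppose that both are Sobolev functions or both are flux functions. We claim that \eqref{eq:area} holds with $J=[0,1]$. The argument combines the treatment of large disks in the study of level sets in \cite[Chapter 3]{Nt20} with a covering argument in the spirit of \cite{HK95}.

We may assume that $u$ and $v$ are both straight. Define $\Phi$, $B_i$, $\nu$, and $a$ as in Proposition \ref{prop:area}. Let $Z$ be the set of points of $(0,1)^2\setminus\bigcup B_i$ that satisfy \eqref{eq:density}. It suffices to show that $Z$ is null. By (T2), each $z\in Z$ has a preimage $p=p(z)$, which must lie in $V\cap S^\circ$. Fix $\Lambda$, and let $Z_\Lambda=\{z\in Z:\Lambda(p(z))=\Lambda\}$.

Let $z\in Z_\Lambda$, and put $s(t)=\diam\Phi(\br B(p,t))$ for small $t$. Straightness gives $s(t)=\diam\Phi(C_t)$. If $r$ is a small $\Lambda$-radius at $p$, then
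\[
s(t)\le\ell_a(C_t)\qquad\text{for a.e.\ }t\in[r/2,r].
\]
For Sobolev functions this follows from \eqref{eq:ug} and \eqref{eq:circles}. For flux functions it follows from \eqref{eq:flux}, since $\nu\{\gamma:\gamma\cap S\cap C_t\ne\emptyset\}=0$ for a.e.\ $t$ by Fubini's theorem.

Let $t\in[2r/3,5r/6]$. If $Q_i$ meets $C_t$ and $\partial Q_i\not\subset A(p,r)$, then $\delta_i\ge r/6$, so there are at most $36\Lambda$ such disks. Each has $\dist(z,B_i)\le s(t)$. Hence $a_i\le s(t)/(72\Lambda)$ by \eqref{eq:density}, provided $r$ is small. These disks thus contribute at most $s(t)/2$ to $\ell_a(C_t)$. We absorb this contribution and integrate in $t$. With $d_i=\diam\partial Q_i$, we obtain
\begin{equation}\label{eq:s}
s(r/2)\le\frac{12}r\sum_{\partial Q_i\subset A(p,r)}a_id_i .
\end{equation}

Fix $n$. For each $z\in Z_\Lambda$ choose such an $r\le1$, so small that only indices $i>n$ occur in \eqref{eq:s}. By the basic covering lemma there are countably many of the pairs $(p_k,r_k)$ such that the balls $B(p_k,r_k/10)$ are disjoint and the balls $B(p_k,r_k/2)$ cover $p(Z_\Lambda)$. If $s_k$ denotes the left side of \eqref{eq:s}, then the outer measure of $Z_\Lambda$ is at most $\sum s_k^2$.

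Let $c_k\ge0$ with $\sum c_k^2=1$. Then
\[
\sum_kc_ks_k\le12\sum_{i>n}a_ie_i,\qquad\text{where}\quad e_i=d_i\sum_{k:\,\partial Q_i\subset A(p_k,r_k)}\frac{c_k}{r_k}.
\]
The sum of $d_i^2$ over the circles $\partial Q_i\subset A(p_k,r_k)\cap A(p_l,r_l)$ is at most $\Lambda\min\{r_k,r_l\}^2$, and it vanishes unless the annuli meet. So it is at most $\Lambda|B(p_k,3r_k)\cap B(p_l,3r_l)|$. Expanding the squares, we find
\[
\sum_ie_i^2\le\Lambda\Bigl\|\sum_k\frac{c_k}{r_k}\chi_{B(p_k,3r_k)}\Bigr\|_{L^2}^2\le C\Lambda\Bigl\|\sum_k\frac{c_k}{r_k}\chi_{B(p_k,r_k/10)}\Bigr\|_{L^2}^2\le C\Lambda .
\]
The middle step is Bojarski's lemma \cite{Boj88}: dilating the balls in such a sum by a fixed factor increases its $L^2$ norm by at most a constant factor. By duality, $\sum s_k^2\le C'\Lambda\sum_{i>n}a_i^2$, which tends to $0$ as $n\to\infty$. Hence each $Z_\Lambda$ is null, and the claim follows.

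Steps 1 and 2 make continuous potentials and Corollary \ref{cor:flux} available. By Step 3, the proof of Corollary \ref{cor:one} now gives $M(V)M^*(V)=1$.
\end{proof}

In particular, by \eqref{eq:fat}, \emph{every square carpet of area zero is reciprocal}.

\section{Definition of $f$}\label{sec:def}

In Sections \ref{sec:def}--\ref{sec:reg} the carpet $S$ is reciprocal. Make $\Omega=\Ch\setminus\br Q_0$ a quadrilateral by any choice of sides, and let $D=M(\Omega)$. By Corollary \ref{cor:one}, $M^*(\Omega)=1/D$. Let $u,v\colon\br\Omega\to[0,1]$ be the straightened potentials of the two extremal weights. They satisfy \eqref{eq:sides}, so by Proposition \ref{prop:area},
\[
1\le\sum_{i\ge1}\osc_{Q_i}u\cdot\osc_{Q_i}v\le\Bigl(\sum_{i\ge1}(\osc_{Q_i}u)^2\Bigr)^{1/2}\Bigl(\sum_{i\ge1}(\osc_{Q_i}v)^2\Bigr)^{1/2}\le D^{1/2}D^{-1/2}=1 .
\]
Equality holds throughout. Hence the numbers $\rho_i=\osc_{Q_i}u$ satisfy $\sum\rho_i^2=D$ and $\osc_{Q_i}v=\rho_i/D$. Define
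\[
f=(u,Dv)\colon\br\Omega\to[0,1]\times[0,D].
\]
For $i\ge1$ the set $f(\br Q_i)$ lies in the closed square $\br S_i=u(\br Q_i)\times Dv(\br Q_i)$ of side length $\rho_i$, which for the moment may be a point. These squares cover almost all of the rectangle by Proposition \ref{prop:area}, and their areas add up to $D$. So their interiors $S_i$ are disjoint. Let $S_0$ be the exterior of the rectangle in $\Ch$. The set
\[
\RR=\Ch\setminus\bigcup_{i\ge0}S_i
\]
has area zero. By Lemmas \ref{lem:potential} and \ref{lem:cover},
\begin{equation}\label{eq:fug}
\diam f(\gamma)\le\sqrt2\,\ell_\rho(\gamma)\qquad\text{for a.e.\ good path }\gamma\subset\br\Omega .
\end{equation}

\section{Injectivity of $f$}\label{sec:inj}

\begin{lemma}\label{lem:light}
For every $z$, the set $Z=S\cap f^{-1}(z)$ contains no non-trivial continuum.
\end{lemma}

\begin{proof}
Call $Q_i$ \emph{special} if $i=0$, or if $\rho_i>0$ and $z\in\br S_i$. There are at most five special disks. Suppose that $Z$ contains a non-trivial continuum $C$. We construct a quadrilateral $V$ with no special disk, such that $\Theta_1\cap Z=\emptyset$ and every path in $\Gamma(\Theta_1,\Theta_3;\br V)$ meets $f^{-1}(z)$. Fix a point $o\in S^\circ\setminus Z$.

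\textbf{Case 1:} $C\subset\partial Q_j$ for some $j\ge0$. Collapse the other disks. Join an interior point of an arc of $C$ to $o$ by an arc outside $\br Q_j$ that avoids the marked points. A thin region along this arc lifts to the required $V$, with $\Theta_3\subset C$ and with $\Theta_1$ near $o$.

\textbf{Case 2:} $\pi(C)$ is non-trivial. Identify the complement of $\pi(o)$ with the plane, so that the projection of $\pi(C)$ to the vertical axis is a non-trivial interval. The set $\pi(Z)$ is bounded. Choose a horizontal strip that is crossed by $\pi(C)$ and whose closure contains no special marked point. Cut off its two ends far from $\pi(Z)$. We can do this so that the resulting rectangle has no marked point on its boundary. Let $V$ be its lift, with $\Theta_1,\Theta_3$ corresponding to the two ends. By (T2) and (T3), each path in $\Gamma(\Theta_1,\Theta_3;\br V)$ meets either $C$ or a set $\br Q_i\subset V$ that touches $C$. In the latter case $\br S_i=\{z\}$, because $Q_i$ is not special. So the path meets $f^{-1}(z)$.

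In both cases $\br V\subset\br\Omega$. Let $0<r<\dist(z,f(\Theta_1))$. On each path in $\Gamma(\Theta_1,\Theta_3;\br V)$ the function $|f-z|$ takes all values in $[0,r]$. By \eqref{eq:fug} and Lemma \ref{lem:cover}, this function satisfies \eqref{eq:cover} on a.e.\ good path in $\br\Omega$. So the weight
\[
\lambda^r_i=r^{-1}\diam(\br S_i\cap\br B(z,r)),\qquad Q_i\subset V,
\]
is weakly admissible. These weights are bounded in $\ell^2$ by \eqref{eq:fat}. They tend to $0$ coordinatewise as $r\to0$, since $V$ has no special disk. By Mazur's lemma $M(V)=0$, contradicting (Q).
\end{proof}

\begin{prop}
The set $\RR$ is a square carpet, and $f|_S$ is a homeomorphism onto $\RR$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:light}, $\rho_i>0$ for all $i\ge1$. Every neighborhood of a point $p\in S$ contains infinitely many disks. If $f(p)$ belonged to an open square $S_j$, then $S_j$ would contain other squares, which is impossible. Thus $f(S)\subset\RR$, and $f(\partial Q_i)\subset\partial S_i$ for all $i\ge0$.

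Identify $\br Q_i$ and $\br S_i$ with the closed unit ball, and redefine $f$ in each $Q_i$, $i\ge0$, by $f(t\zeta)=tf(\zeta)$ for $|\zeta|=1$ and $0\le t<1$. We obtain a continuous map $f\colon\Ch\to\Ch$ with $f^{-1}(S_i)=Q_i$ and $f^{-1}(\RR)=S$. By \eqref{eq:sides}, the map $f\colon\partial Q_0\to\partial S_0$ has degree $\pm1$. Hence $f$ has degree $\pm1$ and is surjective.

Suppose that $f(p)=f(q)=z$ for distinct points $p,q\in S$. The compact set $f^{-1}(z)$ is totally disconnected by Lemma \ref{lem:light}. So there is an open set $U\ni p$ with $q\notin\br U$ and $z\notin f(\partial U)$. The local degree $\deg(f,U,\cdot)$ is constant near $z$. However, it equals $\pm1$ on $S_i$ if $Q_i\subset U$, and it equals $0$ on $S_i$ if $Q_i\cap\br U=\emptyset$. Small disks near $p$ and near $q$ give squares of both types arbitrarily near $z$. This is a contradiction.

So $f$ is injective on $S$, and therefore in each disk as well. It is a homeomorphism of $\Ch$ that maps $S$ onto $\RR$.
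\end{proof}

\section{Regularity of $f$ and $f^{-1}$}\label{sec:reg}

We identify $S$ with $\RR$ by means of $f$. The carpet then has two metrics: $d$ and the Euclidean metric $e$ of $\RR$. It is reciprocal for both. By \eqref{eq:fug}, Lemma \ref{lem:transfer} applies with $d'=e$, $\lambda_i=\sqrt2\rho_i$ for $i\ge1$, and $\lambda_0=\diam\RR$. Thus
\begin{equation}\label{eq:half}
\md_d\Gamma(E,F)\le\md_e\Gamma(E,F),\quad\text{and $e$-Sobolev functions are $d$-Sobolev.}
\end{equation}
There is no analogue of \eqref{eq:fug} for $f^{-1}$, since the $d$-diameters of the peripheral circles need not be square-summable. For the reverse statements we use the following criterion instead, which is valid in every carpet satisfying (P).

\begin{lemma}\label{lem:criterion}
Let $w$ be continuous on a block $X$, with $\lambda=(\osc_{Q_i}w)_{Q_i\subset X}\in\ell^2$. If $w$ is not a Sobolev function, then on some block $X'\subset X$ there is a frame $(\hat w,y)$ that violates \eqref{eq:area}, where $\hat w$ is a Lipschitz function of $w$ and $y$ is a flux function.
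\end{lemma}

\begin{proof}
The good paths $\gamma\subset\inter X$ with $\osc_\gamma w>\ell_\lambda(\gamma)$ form a family of positive modulus. By Lemma \ref{lem:cover}, each of them has a subpath $\gamma'$ with $\ell_\lambda(\gamma')<\frac1{10}\osc_{\gamma'}w$. Since $\gamma'$ is good and non-constant, its points that lie in disks are dense in it. So $\gamma'$ meets two disks $Q_j,Q_k$ with
\[
\Delta_{jk}:=\min_{\br Q_k}w-\max_{\br Q_j}w>4\ell_\lambda(\gamma').
\]
By Lemma \ref{lem:reduce} and countable subadditivity, there is a pair $j,k$ for which the following Borel family has positive modulus: the good reduced arcs in $\inter X$ from $\partial Q_j$ to $\partial Q_k$ that meet $\br Q_j\cup\br Q_k$ only at their endpoints and satisfy $\ell_\lambda<\Delta_{jk}/4$. Apply Lemma \ref{lem:diffuse} in the block $X'=X\setminus(Q_j\cup Q_k)$. We obtain a diffuse probability measure $\nu$ on this family, with barycenter in $\ell^2$.

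Choose an arc of the family in the support of $\nu$. It crosses the closed annulus $X_0=\Ch\setminus(Q_j\cup Q_k)$. Take two disjoint arcs $\Theta_2,\Theta_4$ that cross $X_0$ and miss the chosen arc. They cut $X_0$ into two closed Jordan regions. Let $W$ be the one that contains the chosen arc, with sides $\Theta_1\subset\partial Q_j$ and $\Theta_3\subset\partial Q_k$. The arcs contained in $W$ have positive measure. We restrict $\nu$ to them and normalize it, and we denote its barycenter by $b$.

With $\theta$ as in \eqref{eq:stream}, set $y=\min\{\theta,1-\theta\}$ on $W$ and $y=0$ on $X_0\setminus W$. This continuous function satisfies the inequality in \eqref{eq:flux} for all continua $L\subset X_0$. This is clear if $L\subset W$. Otherwise, each point of $L\cap W$ is joined to $\Theta_2\cup\Theta_4$ by a continuum in $L\cap W$, so that $0\le y\le\nu\{\gamma:\gamma\cap L\ne\emptyset\}$ on $L$.

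In particular, $y$ is constant on each of the finitely many components of $\Ch\setminus\inter X$. By (T2), for $t\in(0,1/2)$ the set $\{y=t\}$ contains a continuum joining $\partial Q_j$ to $\partial Q_k$. Let $\hat w$ be the function $(w-\max_{\br Q_j}w)/\Delta_{jk}$, truncated to $[0,1]$. Then $(\hat w,y)$ is a frame on $X'$ over $(0,1/2)$, with $E_0=\partial Q_j$ and $E_1=\partial Q_k$. On the other hand, by \eqref{eq:bary},
\[
\sum_{Q_i\subset X'}\osc_{Q_i}\hat w\cdot\osc_{Q_i}y\le\frac1{\Delta_{jk}}\sum_i\lambda_ib_i\le\frac14 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:same}
Every $d$-Sobolev function is $e$-Sobolev.
\end{prop}

\begin{proof}
First, every $e$-flux function is $e$-Sobolev. Otherwise Lemma \ref{lem:criterion} would give a frame of two $e$-flux functions that contradicts Proposition \ref{prop:area}(ii).

Now suppose that $w$ is $d$-Sobolev but not $e$-Sobolev. Lemma \ref{lem:criterion}, applied with the metric $e$, gives a frame $(\hat w,y)$ that violates \eqref{eq:area}. The function $\hat w$ is $d$-Sobolev. The function $y$ is an $e$-flux function, hence $e$-Sobolev, hence $d$-Sobolev by \eqref{eq:half}. This contradicts Proposition \ref{prop:area}(i) for the metric $d$.
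\end{proof}

\begin{proof}[Proof of \textup{(a)}$\Rightarrow$\textup{(b)} in Theorem \ref{thm:main}]
By \eqref{eq:half} we may assume that $\md_d\Gamma(E,F)<\infty$. Let $\lambda$ be extremal for this modulus, and let $w$ be its potential on $\Ch$. By Proposition \ref{prop:same}, $w$ is $e$-Sobolev. Since $\osc_{Q_i}w\le\lambda_i$, the weight $\lambda$ is weakly admissible for $\Gamma(E,F)$ with respect to $e$. Thus $\md_e\Gamma(E,F)\le\md_d\Gamma(E,F)$, and \eqref{eq:half} gives equality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:all}]
We treat the map just constructed, which suffices by the uniqueness proved below. Let $\lambda_i=\diam_d\partial Q_i$. The function $d(\cdot,p)$ maps $\gamma\cap S$ to a null set whenever $\gamma$ is $d$-good. So its extension to $\Ch$ satisfies \eqref{eq:ug} for all $d$-good paths. By Proposition \ref{prop:same}, it satisfies \eqref{eq:ug} for a.e.\ $e$-good path, simultaneously for all $p$ in a countable dense subset of $S$. Hence Lemma \ref{lem:transfer} applies in both directions.
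\end{proof}

\section{Necessity and uniqueness}\label{sec:nec}

The implication (b)$\Rightarrow$(c) is trivial. Let $f$ be as in (c). After a similarity and a relabeling of the disks, $f$ maps $\partial Q_0$ to the outer rectangle $\partial([0,1]\times[0,D])$. As before, we identify $S$ with $\RR$ and write $e$ for the Euclidean metric, $S_i$ for the disks, and $\rho_i$ for the side lengths of the squares. Let $x$ denote the first coordinate function.

\begin{lemma}\label{lem:necessary}
There is $\lambda\in\ell^2$ such that $e(p,q)\le\ell_\lambda(\gamma)$ for a.e.\ $d$-good path $\gamma$ with endpoints $p,q\in S$.
\end{lemma}

\begin{proof}
It suffices to treat $x$, since the other coordinate is similar. Fix $n$. For $1\le k\le n$ consider the continua $E_k=\RR\cap\{x\le(k-1)/n\}$ and $F_k=\RR\cap\{x\ge k/n\}$, and the open vertical strip between them. Give $S_0$ the weight $1$, and give each square $n$ times the width of its intersection with the strip. This shows that $\md_e\Gamma(E_k,F_k)\le nD+1$.

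By (c) there is a $d$-admissible weight $\lambda^k$ for $\Gamma(E_k,F_k)$ with $\|\lambda^k\|^2\le2K(nD+1)$. We may assume that $\lambda_i^k\le1$. We may also assume that $\lambda^k$ vanishes on the squares that miss the strip, because a path that meets $E_k\cup F_k$ only at its endpoints enters no such square.

Put $\mu^n=\frac1n\sum_k\lambda^k$. A square with $\rho_i\ge1/n$ meets at most $3n\rho_i$ strips, so $\mu^n_i\le3\rho_i$. Any other square meets at most two strips, so $(\mu_i^n)^2\le2n^{-2}\sum_k(\lambda_i^k)^2$. Therefore
\[
\|\mu^n\|^2\le1+9D+4K(D+1).
\]
A $d$-good path with endpoints $p,q\in S$ satisfies $\ell_{\mu^n}(\gamma)\ge|x(p)-x(q)|-2/n$. The lemmas of Mazur and Fuglede allow us to pass to a weak limit of the $\mu^n$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}$\Rightarrow$\textup{(a)} in Theorem \ref{thm:main}]
Recall that $(\RR,e)$ is reciprocal, with $\kappa=1$. By Lemmas \ref{lem:necessary} and \ref{lem:transfer}, the metric $d$ satisfies (P), and $M_d(V)\le M_e(V)$ for every quadrilateral. By (c) it also satisfies (L). It remains to prove that $M_d(V)\ge M_e(V)$, for then the same holds for $M^*$.

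We claim that each point $p\in S\cap\br V$ outside $\Theta_2\cup\Theta_4$ is $d$-regular for $X=\br V$, $E=\Theta_1$, $F=\Theta_3$. Take a neighborhood $U_1$ of $p$ that meets at most one side of $V$. Take an open neighborhood $U_0$ with $\br U_0\subset U_1$ that contains neither $\Theta_1$ nor $\Theta_3$. Let $C\supset\Theta_1$ and $C'\supset\Theta_3$ be disjoint continua in $S\cap\br V$ that meet a much smaller neighborhood $U$. They contain continua $L,L'\subset\br U_0$ that join $U$ to $\partial U_0$.

By Lemma \ref{lem:regular} for $e$ and by (c), $\md_d\Gamma(L,L')$ is as large as we wish if $U$ is small. The paths of this family that leave $U_1$ have $d$-modulus at most $\md_e\Gamma(\br U_0,\Ch\setminus U_1)$, by Lemma \ref{lem:transfer}. This is finite, as one sees from a weight proportional to the spherical diameters of the $S_i$. Hence the paths that stay in $U_1$ have arbitrarily large $d$-modulus. Each of them has a minimal subpath joining $C$ and $C'$. This subpath lies in $\br V$, because $\partial V\cap U_1$ is contained in one of $C,C'$. The claim follows.

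Let $u$ be the potential of the extremal weight for $M_d(V)$. It is continuous off $\Theta_2\cup\Theta_4$. Let $v$ be the potential of the extremal weight for $M_e^*(V)$. It is continuous on $\br V$, and it is $d$-Sobolev by Lemma \ref{lem:transfer}. Given $\varepsilon>0$, use (T1) to cut thin strips along $\Theta_2$ and $\Theta_4$ off $V$. We obtain a quadrilateral $V'$ whose closure misses $\Theta_2\cup\Theta_4$, with $v<\varepsilon$ and $v>1-\varepsilon$ on its two new sides. Then $(u,v)$ is a frame of $d$-Sobolev functions on $\br{V'}$ over $(\varepsilon,1-\varepsilon)$. Proposition \ref{prop:area}(i) gives
\[
(1-2\varepsilon)^2\le M_d(V)M_e^*(V)=M_d(V)/M_e(V).
\]
We finish by letting $\varepsilon\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Corollary \ref{cor:one} gives $\kappa=1$. Let $f\colon S\to\RR$ be the map of Section \ref{sec:def}. Let $f'\colon S\to\RR'\subset[0,1]\times[0,D']$ satisfy (c) and the same normalization of the sides, and let $\rho_i'$ be the side lengths of its squares. Thus $\sum\rho_i^2=D$ and $\sum(\rho_i')^2=D'$. Write $f'\circ f^{-1}=(u',v')$.

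By Lemma \ref{lem:necessary}, the coordinates of $f'|_S$ extend to $d$-Sobolev functions on $\Ch$. So $u'$ and $v'$ are Sobolev functions for $\RR$, by Proposition \ref{prop:same}. For each $\sigma\in\ell^2$, almost every horizontal or vertical segment crossing the rectangle of $\RR$ is good and has finite $\sigma$-length. So \eqref{eq:ug} holds for $u'$ and $v'$, with the weight $\rho'$, on almost every such segment and on all its subsegments. Integrating over the segments, we obtain
\[
\max\{D,D'\}\le\sum_i\rho_i\rho_i'\le(DD')^{1/2}.
\]
Hence $D=D'$ and $\rho=\rho'$.

Let $p\in\RR$ lie on one of these horizontal segments. Applying \eqref{eq:ug} on either side of $p$ gives $u'(p)\le x(p)$ and $1-u'(p)\le1-x(p)$. Such points are dense in $\RR$, so $u'=x$. In the same way $v'$ is the second coordinate. Thus $f'=f$.

Finally, every map as in (c) has this normalization, up to a similarity, for some choice of $Q_0$ and of the sides. So it satisfies (b).
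\end{proof}

\section{Two examples}\label{sec:ex}

Let $\RR\subset[0,1]^2$ be the standard Sierpi\'nski carpet.

\begin{example}
\emph{A planar carpet of area zero with $\sum\diam(\partial Q_i)^2<\infty$ need not be reciprocal.} The segment $L=[\frac14,\frac34]\times\{\frac14\}$ lies in $\RR^\circ$; let $c$ be its midpoint. The Lipschitz map
\[
\psi(z)=\dist(z,L)\frac{z-c}{|z-c|}
\]
collapses $L$ to $0$ and maps $\C\setminus L$ homeomorphically onto $\C\setminus\{0\}$. So $S=\psi(\RR)$ is a carpet of area zero with square-summable diameters, and $0\in S^\circ$. For a.e.\ $t\in[\frac14,\frac34]$ the path $\psi(\{t\}\times[0,\frac14])$ is good, and it joins the outer circle to $0$. Integrating in $t$, we see that every admissible weight for these paths satisfies $\frac12\le\sum\lambda_i\rho_i\le\|\lambda\|$, where the $\rho_i$ are the side lengths of the squares of $\RR$. So (P) fails at $0$. By Theorem \ref{thm:main}, no map as in (c) exists.
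\end{example}

\begin{example}
\emph{The assumptions of Theorem \ref{thm:LSS} do not imply square-summability.} Fix $p\in\RR^\circ$, and let $\psi(p+te^{i\alpha})=p+te^{i(\alpha+g(t))}$. Here $g$ is continuous on $(0,\infty)$, constant for $t\ge1$ and on each interval $[4^{-n}/2,4^{-n}]$, and linear on each interval $[4^{-n-1},4^{-n}/2]$. For large $n$, the annulus corresponding to the latter interval contains infinitely many squares. Choose the slope so large that $16^n$ of them have images of diameter at least $4^{-n-1}$. Then the carpet $\psi(\RR)$ has area zero, and its diameters are not square-summable. It satisfies \eqref{eq:LSS} by \eqref{eq:fat}, because $\psi$ is a rotation on each $A(p,4^{-n})$ and is locally bi-Lipschitz away from $p$.
\end{example}

\end{document}
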